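\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\theoremstyle{plain}
\newtheorem{theorem}[defi]{Theorem}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{lemma}[defi]{Lemma}
\newtheorem{cor}[defi]{Corollary}
\numberwithin{equation}{section}
\newcommand{\D}{\mathbb D}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CA}{\mathcal A}
\newcommand{\CE}{\mathcal E}
\newcommand{\CS}{\mathcal S}
\newcommand{\CT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\,\mathrm d}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\one}{\mathbf 1}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\spec}{spec}

\begin{document}

\title{Which sequences are Steklov spectra of rough planar domains?}
\author{Claude}
\date{Autonomous unpublished manuscript}

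\begin{abstract}
We determine all simple discrete Steklov spectra of bounded planar domains whose boundary has finite length and contains a smooth arc: they are exactly the strictly increasing unbounded sequences which start at zero and have bounded gaps. Every eigenvalue is prescribed exactly, and the perimeter can be taken arbitrarily small. In particular, discreteness of the spectrum does not imply Weyl's law, and the spectrum of a rough domain determines neither its perimeter nor its dimension. The proof combines a self-similar tree of resonators with a fixed point argument and a conformal map of Keldysh--Lavrentiev type.
\end{abstract}
\maketitle

\section{Introduction and main results}

\subsection{Weyl's law and the inverse problem}
Let $\Omega\subset\mathbb R^2$ be a bounded domain whose boundary has finite length $|\partial\Omega|$, length meaning one-dimensional Hausdorff measure. We study the Steklov problem
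\[
 \Delta u=0\ \text{ in }\Omega,\qquad \partial_\nu u=\sigma u\ \text{ on }\partial\Omega,
\]
with eigenvalues $0=\sigma_0(\Omega)\le\sigma_1(\Omega)\le\dots$ defined variationally in \eqref{eq:minmax} below. For regular boundaries they obey Weyl's law
\begin{equation}\label{eq:weyl}
 \sigma_k(\Omega)\sim\pi k/|\partial\Omega|.
\end{equation}
Karpukhin, Lagac\'e and Polterovich \cite{KLP} proved \eqref{eq:weyl} for surfaces with boundary conformal factor in $\mathrm L\log\mathrm L$, including Lipschitz ones. Rozenblum \cite{Roz} then treated Lipschitz domains in every dimension. It is asked in \cite[Section 4]{KLP} whether \eqref{eq:weyl} can fail for a domain with discrete spectrum.

We consider the broader question of which sequences are Steklov spectra at all. For smooth surfaces the constraints are severe: up to $O(k^{-\infty})$, the spectrum is a finite union of arithmetic progressions \cite{GPPS}. Our main result says that when smoothness is required only on one arc, a single constraint on simple spectra survives. We say that $\partial\Omega$ \emph{contains a smooth arc} if, near some boundary point, $\Omega$ is the region above a $\mathrm C^\infty$ graph.

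\begin{theorem}\label{thm:main}
Let $0=\tau_0<\tau_1<\tau_2<\dots$ tend to infinity. The following are equivalent.
\begin{enumerate}
\item[(i)] $\sup_k(\tau_{k+1}-\tau_k)<\infty$.
\item[(ii)] There is a bounded domain $\Omega\subset\mathbb R^2$, whose boundary has finite length and contains a smooth arc, such that $\sigma_k(\Omega)=\tau_k$ for every $k\ge0$.
\end{enumerate}
When they hold, $|\partial\Omega|$ can be taken arbitrarily small, with $\partial\Omega$ consisting of countably many disjoint rectifiable Jordan curves and a set of length zero.
\end{theorem}

No lower bound on the gaps and no regularity of growth is assumed.

\begin{cor}\label{cor}
Each of the following is the Steklov spectrum of bounded planar domains of arbitrarily small perimeter:
\begin{enumerate}
\item[(a)] the sequences $k^\alpha$ for $0<\alpha\le1$, and $\log(1+k)$;
\item[(b)] the Steklov spectrum, if it is simple, of any smooth compact connected Riemannian manifold with boundary of dimension at least two.
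\end{enumerate}
\end{cor}

In (b) the gaps are bounded because the Dirichlet-to-Neumann map is a bounded perturbation of the square root of the boundary Laplacian. Simplicity is generic among smooth Euclidean domains \cite{Wang}. Part (a) answers the question of \cite{KLP} for domains of finite perimeter. Our domains are infinitely connected, whereas those of \cite{KLP} have finite topology.

The closest results known to us prescribe finitely many eigenvalues, or the essential spectrum. Colin de Verdi\`ere \cite{CdV} prescribed finite parts of Laplace and Neumann spectra, and Jammes \cite{Jam} obtained a Steklov analogue. Hempel, Seco and Simon \cite{HSS} prescribed the essential Neumann spectrum of a bounded domain. As in these works, we create eigenvalues by attaching small resonators. The new difficulty is that the infinitely many eigenvalues already carried by the boundary, and by each resonator, must be placed exactly as well. On the complementary question of uniqueness, see the isospectral convex domains of Hu, Shi and Tang \cite{HST}.

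\subsection{Variational eigenvalues and weighted circle domains}
For a bounded domain $U$ and a finite measure $\mu$ on $\partial U$, set
\begin{equation}\label{eq:minmax}
 \sigma_k(U,\mu)=\inf_{F}\ \sup_{u\in F\setminus\{0\}}\frac{\int_U|\nabla u|^2}{\int u^2\de\mu},
\end{equation}
where $F$ runs over the $(k+1)$-dimensional subspaces of $\mathrm C(\overline U)\cap\mathrm W^{1,2}(U)$ on which the denominator is definite. We omit $\mu$ when it is length.

\begin{defi}
A \emph{weighted circle domain} is a pair $(U,\mu)$ as follows. The domain $U$ is the unit disc $\D$ minus a sequence of disjoint closed discs and a set of length zero. Its boundary consists of $C_0=\partial\D$, the circles $C_1,C_2,\dots$ bounding these discs, and that null set, and $U$ coincides with $\D$ near some point of $C_0$. The finite measure $\mu$ is carried by the circles and has a continuous density $\beta$ on each, with $\beta=1$ on $C_0$, $\beta>1$ on the others, and $\min_{C_j}\beta\to\infty$.
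\end{defi}

Most of the paper is devoted to the following weighted statement.

\begin{theorem}\label{thm:weighted}
There is an absolute constant $\eps>0$ with the following property. If $0=\tau_0<\tau_1<\dots\to\infty$ and $\tau_{k+1}-\tau_k\le\eps^2$ for all $k$, then some weighted circle domain with $\mu(\partial U)\le4\pi$ satisfies $\sigma_k(U,\mu)=\tau_k$ for all $k$.
\end{theorem}

In \cite{KLP} a conformal map turns a rough boundary into a weight. We go in the opposite direction.

\begin{prop}\label{prop:real}
For every weighted circle domain $(U,\mu)$ there are a bounded planar domain $\Omega$, whose boundary contains a smooth arc, and a homeomorphism $\phi:\overline U\to\overline\Omega$, conformal in $U$, such that $\phi_*\mu$ is the length measure of $\partial\Omega$.
\end{prop}

Such a map preserves the test functions and both integrals in \eqref{eq:minmax}. To deduce (i)$\Rightarrow$(ii), apply these two results to $\tau_k/D$ with $D$ large and shrink the domain by the factor $D$. Its perimeter is then at most $4\pi/D$.

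\subsection*{Plan of the paper}
Section \ref{sec:conf} proves (ii)$\Rightarrow$(i) and Proposition \ref{prop:real}. In Section \ref{sec:tree} we attach four resonators for each double eigenvalue $n$ of the disc, so as to split it into six independently adjustable eigenvalues. Each resonator is a small circle, whose own spectrum is treated in the same way. Section \ref{sec:count} shows that, uniformly in the frequency, the resonators barely disturb one another. Section \ref{sec:proof} tunes them all by a fixed point argument, and Section \ref{sec:remarks} discusses what remains open.

\section{Quasimodes and conformal maps}\label{sec:conf}

\begin{proof}[Proof of \textup{(ii)}$\Rightarrow$\textup{(i)}]
Complete the test functions in the norm $(\int_\Omega|\nabla u|^2+\int_{\partial\Omega}u^2)^{1/2}$. Since $\sigma_k\to\infty$, the trace is compact on the completion. There are thus eigenfunctions $\psi_k$ whose traces form an orthonormal basis of $\mathrm L^2(\partial\Omega)$, and the $\psi_k/\sqrt{1+\sigma_k}$ are orthonormal in the completion.

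Extend the arc length parameter of the smooth arc almost holomorphically to a function $S$, oriented so that $\operatorname{Im}S$ is comparable to the distance to the arc. Extend a nonzero cutoff on the arc almost holomorphically to a function $X$ with small support. For $u=Xe^{i\sigma S}$ we have $\Delta u=O(\sigma^{-\infty})$, and the Cauchy--Riemann equations on the arc give $\partial_\nu u-\sigma u=O(1)$. By Green's formula and the Friedrichs inequality near the arc,
\[
 (\sigma_k-\sigma)\int_{\partial\Omega}u\psi_k=f_k+\sqrt{1+\sigma_k}\,g_k,\qquad \|f\|_{\ell^2}=O(1),\quad\|g\|_{\ell^2}=O(\sigma^{-\infty}).
\]
If $\sigma$ is at distance $d\ge1$ from the spectrum, Parseval's identity gives $\|X\|_{\mathrm L^2(\partial\Omega)}\le C/d+O(\sigma^{-\infty})$. Hence $d$ stays bounded as $\sigma\to\infty$.
\end{proof}

The next argument adapts the idea behind the non-Smirnov domains of Keldysh and Lavrentiev \cite{KL}; see also \cite{DSS}.

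\begin{proof}[Proof of Proposition \ref{prop:real}]
Let $X_j$ be $\overline\D$ minus the first $j$ open discs. Starting from the identity, we construct smooth embeddings $\phi_j$ of $X_j$, holomorphic in the interior, such that
\begin{equation}\label{eq:short}
 |\phi_j'|=1\ \text{ on }C_0,\qquad|\phi_j'|<\beta\ \text{ on every }C_i,\ i\ge1 .
\end{equation}
Step $j$ acts on one circle $C=\{|z-z_0|=r\}$ among $C_1,\dots,C_j$, and each circle is chosen infinitely often. Write $f=\phi_{j-1}$, $\zeta=r/(z-z_0)$, and $\vartheta=\frac13\min(1,\beta/|f'|-1)$ on $C$. Choose a Laurent polynomial $P(\zeta)$ with $|P-\vartheta|\le\vartheta/2$ on $C$, and put
\[
 f_N=f-N^{-1}(z-z_0)f'P\zeta^N,\qquad\text{so that}\qquad f_N'=f'(1+P\zeta^N)+O(1/N).
\]
For large $N$ the maximum principle gives $|P\zeta^N|\le1/2$ on $X_j$. Then $f_N$ is injective. For nearby points $z,z'$ this follows by integrating $f_N'$ along a path of length at most $1.1|z-z'|$, and for the other pairs from $f_N\to f$.

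On $C$ we have $|f_N'|\le(|f'|+\beta)/2+o(1)$. Only finitely many other circles have $\min\beta\le2\sup|f'|$, and on these, as on $C_0$, $f_N\to f$ smoothly. Let $g$ be holomorphic inside $f_N(C_0)$, with $g'\neq0$ and $|g'\circ f_N|=1/|f_N'|$ on $C_0$. It is found by solving a Dirichlet problem for $\log|g'|$ and, suitably normalised, tends smoothly to the identity. So $\phi_j=g\circ f_N$ satisfies \eqref{eq:short} for large $N$.

For $0\le t<1$, the mean of $|1+te^{i\theta}|$ is at least $1+t^2/4$, and the mean of its logarithm is zero. Hence, as $N\to\infty$,
\[
 \int_C|\phi_j'|\ge\int_C|f'|(1+\vartheta^2/16)-o(1),\qquad\int_C\log|\phi_j'|=\int_C\log|f'|+o(1).
\]
On the other circles bounding $X_j$ both integrals change by $o(1)$. We make all these errors smaller than $2^{-j}$. On a fixed circle $C$, \eqref{eq:short} then shows that $\int_C|f'|\vartheta^2\to0$ along the steps acting on $C$. Since $\int_C\log|f'|$ is bounded below and $|f'|\le\beta$, the set where $|f'|<t$ has uniformly small length for small $t$. Therefore $\vartheta\to0$ in measure, and $\int_C|f'|\to\mu(C)$ along these steps.

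The modifications are uniformly as small as we wish, and small in any $\mathrm C^m$ norm near the arc where $U$ coincides with $\D$. After step $j$ we take all later ones so small that:
\begin{itemize}
\item pairs of points at distance at least $1/j$ have images a fixed positive distance apart;
\item for each $i\le j$, a fixed inscribed polygon which gives the length of $\phi_j(C_i)$ to within $1/j$ changes its length by at most $1/j$;
\item the image of $\partial U$ stays in a fixed finite open cover of $\phi_j(\partial U)$ by sets whose diameters are at most $1/j$ and sum to at most $\mu(\partial U)+1/j$.
\end{itemize}
The cover exists by \eqref{eq:short} and compactness. The limit $\phi$ is then injective on $\overline U$, conformal in $U$, and regular near the free arc. By lower semicontinuity of length, $|\phi(I)|\le\mu(I)$ for every arc $I\subset C_i$. The second condition gives $|\phi(C_i)|\ge\mu(C_i)$, so equality holds for every arc. By the third, the rest of $\phi(\partial U)$ has length zero. Take $\Omega=\phi(U)$.
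\end{proof}

\section{A tree of resonators}\label{sec:tree}

We call the elements of $\CT=\{\tau_k:k\ge1\}$ \emph{targets}. From now on, constants in $\lesssim$ and $O(\cdot)$ are absolute. In particular they do not depend on $\eps$, which is taken sufficiently small.

\subsection{The elementary cell}
Given $w_0,\dots,w_3$ and $g_0,\dots,g_3>0$ with
\begin{equation}\label{eq:balance}
 g_0+g_2=g_1+g_3=2,
\end{equation}
define
\[
 f_c(x)=x+\frac{g_c}{w_c-x}+\frac{g_{c+2}}{w_{c+2}-x},\qquad c=0,1.
\]
We have $f_c'\ge1$, and $f_c$ has one zero in each of the three intervals cut out by its poles. As reference values take $g_j=1$ and $(w_0,w_1,w_2,w_3)=(-5,3,-3,5)$. The zeros of $f_1$ then lie in $(-1,0)$, $(3,5)$, $(5,6)$, and those of $f_0$ are their negatives. Call these six numbers $x_1^*,\dots,x_6^*$.

The numerator of $f_c$ is
\[
 x^3-(w_c+w_{c+2})x^2+(w_cw_{c+2}-2)x+g_cw_{c+2}+g_{c+2}w_c ,
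\]
so near the reference values the zeros can be chosen freely and determine the parameters continuously. Fix an absolute $\delta\in(0,1/100)$ such that, whenever $|x_i-x_i^*|\le4\delta$ for all $i$, the corresponding parameters satisfy $|g_j-1|\le1/100$, and the eleven numbers $0,w_j,x_i$ lie in $(-6,6)$ and are at least $20\delta$ apart.

Suppose that such a cell is given for every $n\ge1$. Let $\theta_n\in[0,\pi)$ be the residue of $2\pi\log n$ modulo $\pi$. For $a=(n,j)$, with $g_a=g_j$ and $w_j$ taken from the $n$th cell, put
\begin{equation}\label{eq:data}
\begin{gathered}
 \omega_a=n+\eps w_j,\qquad M_a=\frac{\eps^2}{n^2},\qquad\theta_a=\theta_n+\frac{\pi j}{2n},\\
 h_a=\frac1{2n}\log\frac2{g_a},\qquad z_a=e^{-h_a+i\theta_a}.
\end{gathered}
\end{equation}
If $n<n'\le1.1n$, the arcs $I_n=[\theta_n,\theta_n+\frac{3\pi}{2n}]$ and $I_{n'}$ are at least $0.3\pi/n$ apart on the circle. If $n'>1.1n$, the corresponding depths $h_a$ differ by a factor of at least $1.06$. Hence, for a small absolute $c_0$, the discs $B_a$ with centre $z_a$ and radius $\rho_a=c_0/n$ have disjoint doubles, contained in $\{0.6<|z|<1-c_0/n\}$.

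\subsection{Distributing the targets}
We use a rooted tree. Every vertex has one \emph{regular} child for each $a=(n,j)$. The root also has \emph{auxiliary} children, labelled by certain $k\ge1$, with masses $M_k$ chosen below. Put $\kappa=1+2\pi^2\eps^2/3$ and $d_a=\kappa/M_a$ for every child $a$. Each vertex $v$ has a unit of frequency $D_v$: it is $1$ at the root, and $D_a=d_aD_v$ for a child $a$ of $v$. Working \emph{in the units of $v$} means dividing frequencies by $D_v$ and multiplying masses by $D_v$.

Each vertex $v$ receives a set $\CS_v\subset\CT$ which, in its units, meets every interval of length $129\eps^2$ in $(0,\infty)$. The root receives $\CT$. Given $\CS_v$, we select from it, in the units of $v$,
\begin{itemize}
\item for each $n\ge1$ and $1\le i\le6$, a target within $\delta\eps$ of $n+\eps x_i^*$; these are \emph{owned} by $v$;
\item for each $m\ge1$, a target within $\delta\eps$ of $m-1/2$; these are passed on.
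\end{itemize}
Give the child $(n,j)$ the number $\iota=2(4n-3+j)\le8n$, and reserve the odd numbers for auxiliary children. If $2^p\le\iota<2^{p+1}$, child number $\iota$ receives the targets with
\[
 m\equiv2^p+2^{p+1}(\iota-2^p)\pmod{2^{2p+1}} .
\]
These residue classes are disjoint and have modulus at most $2\iota^2$. The required density is therefore inherited by regular children, and by auxiliary children of small mass.

Let $\eta_k$ be $2^{-k}/100$ times the minimum of $\delta\eps$ and the gaps of $\{\tau_i\}\cap[0,\tau_k+1]$. Begin with the tree of regular descendants of the root, and examine $\tau_1,\tau_2,\dots$ in turn. If $\tau_k$ is not yet owned, call it \emph{auxiliary}, and give the root an auxiliary child $k$ together with all its regular descendants. Its disc $B_k$ has centre $2^{-k-2}$ and radius $\rho_k=2^{-k-5}$. We take $M_k\le\eps^22^{-k}$ so small that all targets owned in the new subtree exceed $\tau_k$. A few further conditions of the form $M_k\le c(k,\tau_k,\eta_k,\eps)$ appear below, and we impose them now.

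Every target is now either auxiliary or owned by exactly one vertex; in the second case we call it \emph{regular}. For $v$ other than the root, $\CT_v$ is the set of targets owned by $v$ and its descendants. At the root, $\CT_v=\CT$.

\subsection{The domains}
The parameters are $y=(y_\tau)_{\tau\in\CT}$, subject to
\begin{equation}\label{eq:box}
 |y_\tau-\tau|\le3\delta\eps D_v\ \text{ if $v$ owns }\tau,\qquad|y_{\tau_k}-\tau_k|\le\eta_k\ \text{ if $\tau_k$ is auxiliary}.
\end{equation}
They form a compact convex set $\mathcal Y$ in the product topology. The $n$th cell of $v$ is the one whose zeros are the six numbers $(y_\tau/D_v-n)/\eps$. This determines the data \eqref{eq:data} of its regular children. For an auxiliary child put $\omega_k=y_{\tau_k}$. For every child put
\[
 \ell_a=1/(\omega_aM_a).
\]
Thus $\ell_a\asymp n/\eps^2$ for regular children, and $\ell_k$ is as large as we wish.

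Give each vertex $v$ a copy $\D_v$ of the unit disc, with the measure $\mathrm d\theta/D_v$ on $C_v=\partial\D_v$. For each child $a$, replace $B_a\subset\D_v$ by the image of $\{e^{-\ell_a}<|z|<1\}\subset\D_a$ under
\[
 z\mapsto z_a+\rho_ae^{-\ell_a}/z .
\]
This identifies $\{|z|=e^{-\ell_a}\}$ with $\partial B_a$; we call this circle $\Gamma_a$. Doing so for all descendants of $v$ gives a domain $\Sigma_v\subset\D_v$ with a boundary measure $\mu$. Its total mass is $2\pi\kappa/D_v$ when $v$ is not the root, and in that case we put $U_v=\Sigma_v\setminus\{|z|\le e^{-\ell_v}\}$. At the root we delete the origin and write $U=\Sigma_v$.

The pair $(U,\mu)$ is a weighted circle domain of mass at most $4\pi$. Indeed, the boundary points other than the circles and the origin lie in discs of every generation, and the sums of the diameters of these discs decay geometrically. The discs do not accumulate at $-i$. For $v$ other than the root, the M\"obius map placing $U_v$ in $U$ has its pole in $|z|\le e^{-\ell_v}$, hence bounded distortion on $0.6\le|z|\le1$. So $\min_{C_a}\beta\gtrsim M_ae^{\ell_a}\min_{C_v}\beta$ for each child $a$ of $v$, which gives the conditions on $\beta$.

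Write
\[
 \CE(u)=\frac1{2\pi}\int|\nabla u|^2,\qquad\|u\|^2=\frac1{2\pi}\int u^2\de\mu,\qquad q_s(u)=\CE(u)-s\|u\|^2 .
\]
Let $u$ have finite energy on $\Sigma_v$. Replacing it in each $B_a$ by the harmonic extension of $u|_{\Gamma_a}$ gives $\hat u\in\mathrm W^{1,2}(\D_v)$ with $\CE(\hat u)\lesssim\CE(u)$, because the doubled discs are disjoint. A function on $U_v$ is first extended harmonically to the central disc. The trace of $u$ on $C_v$ is that of $\hat u$, and we denote its mean by $c_v$. For $u$ continuous up to the boundary this is the usual trace.

Eigenvalues of $\Sigma_v$ refer to all functions of finite energy. Those of $U_v$ \emph{always refer to the Dirichlet condition on $\Gamma_v$}. We write $N(s;\cdot)$ for the number of eigenvalues below $s$.

\begin{lemma}\label{lem:apriori}
\textup{(a)} If $v$ is not the root then, in its units, $\|u-c_v\|^2\lesssim\CE(u)$ on $\Sigma_v$. In particular $\sigma_1(\Sigma_v,\mu)\ge2s_0$ for an absolute $s_0\in(0,1/4)$.

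\textup{(b)} The spectra of $\Sigma_v$ and $U_v$ are discrete, and each eigenvalue is continuous on $\mathcal Y$. The eigenvalues of $U$ are given by \eqref{eq:minmax}.
\end{lemma}

\begin{proof}
The mean of $u$ on $\Gamma_a$ differs from $c_a$ by $O((\ell_a\CE(u|_{U_a}))^{1/2})$, and from $c_v$ by $O((\log(1/\rho_a)\CE(u))^{1/2})$. If (a) holds for the children with constant $A$, it follows that
\begin{equation}\label{eq:trace}
 \|(u-c_v)|_{U_a}\|^2\lesssim\Big(\frac A{d_a}+\frac1{\omega_a}\Big)\CE(u|_{U_a})+M_a\log(1/\rho_a)\,\CE(u).
\end{equation}
Let $A_m$ be the best constant when only $m$ generations carry mass. Summing \eqref{eq:trace} gives $A_{m+1}\le C+C\eps^2A_m$, which proves (a).

Similarly, the best constants $A_m'$ for the mass beyond generation $m$ satisfy $A'_{m+1}\le C\eps^2A'_m+C(C\eps^2)^m$, so they tend to zero. Combine this with \eqref{eq:trace} for the children of large index. We find that, for any $v$ and $t>0$, the circles outside a finite family independent of $y$ contribute at most $t(\CE(u)+c_v^2)$ to $\|u\|^2$. Hence the trace is compact.

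Take a large finite subtree, and replace $u$ by its harmonic extension in every $B_a$ which is attached to the subtree but not part of it. The energy of the change tends to zero as the subtree grows, and the new function belongs to $\mathrm W^{1,2}$ of a finitely connected circle domain. Thus restrictions of smooth functions on the plane are dense. This gives \eqref{eq:minmax} and upper semicontinuity in $y$. For lower semicontinuity, take weak limits of eigenfunctions in each $\mathrm W^{1,2}(\D_v)$. The traces converge on each circle, and the uniform tail bound preserves orthonormality.
\end{proof}

\begin{lemma}\label{lem:aux}
If $\tau_k$ is auxiliary, then $U$ has an eigenvalue within $\eta_k$ of $y_{\tau_k}$.
\end{lemma}

\begin{proof}
Write $\ell=\ell_k$. Let $u$ vanish outside $U_k$, equal $(\ell+\log|z|)/(\ell-\log2)$ on $\{e^{-\ell}\le|z|\le1/2\}\subset\D_k$, and equal $1$ on the rest of $U_k$. Suppose that $\CE(\psi)+\|\psi\|^2=1$, and let $m_0,m_1$ be the means of $\psi$ on $\Gamma_k$ and on $|z|=1/2$. Then $|m_0|\lesssim\sqrt k$ and $|m_1-m_0|\le\sqrt\ell$. By Lemma \ref{lem:apriori}(a) and $\omega_kM_k=1/\ell$,
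\[
 q_{\omega_k}(u,\psi)=\frac{m_1-m_0}{\ell-\log2}-\frac{m_1+O(1)}\ell=O(\sqrt k/\ell).
\]
Since $\CE(u)\ge1/\ell$, the spectral theorem puts $(1+\omega_k)^{-1}$ within $O(\sqrt{k/\ell})$ of some $(1+\sigma_j(U,\mu))^{-1}$. It remains to take $M_k$ small.
\end{proof}

\section{Eigenvalue counting}\label{sec:count}

\subsection{The response of a subtree}
Equip $\Gamma_a$ with its uniform probability measure, and let $\Pi$ be the projection onto constants. For $s\notin\spec U_a$, let $u_s$ solve the Steklov equation at frequency $s$ on $U_a$ with value $f=\sum f_je^{ij\theta}$ on $\Gamma_a$. The \emph{response} of $a$ is the form
\[
 V_a(s)[f]=q_s(u_s)-\sum_j|j||f_j|^2 .
\]
The subtracted term is the energy of the harmonic extension of $f$ to a disc. In the units of $v$, define on $\mathrm W^{1,2}(\D_v)$
\[
 b_s(u)=b_s^0(u)+\sum_aV_a(s)[u|_{\Gamma_a}],\qquad b^0_s(u)=\CE(u)-\frac s{2\pi}\int_{C_v}u^2\de\theta ,
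\]
the sum running over the children of $v$. Split off, orthogonally for $q_s$, the functions supported in the $U_a$. This gives
\begin{equation}\label{eq:split}
 N(s;\Sigma_v)=\ind b_s+\sum_aN(s;U_a),
\end{equation}
where $\ind$ is the negative index. It also shows that $b_s$ is nondegenerate exactly when $s\notin\spec\Sigma_v$, and that $b_s$ and $q_s$ then have the same Green's function outside the $B_a$. If $v$ is not the root, we write this function as $-\log|z-z'|+H_v(z,z')$ for $|z|,|z'|\le1/4$.

\begin{lemma}\label{lem:neck}
Let $v$ not be the root and $s\notin\spec\Sigma_v$. Suppose that $H_v-H_v(0,0)=O(\ell_v)$ and that $\ell'=\ell_v+H_v(0,0)$ satisfies $|\ell'|\ge1$. Then $s\notin\spec U_v$, and
\[
 V_v(s)=\Pi/\ell'+O(e^{-\ell_v/2})\ \text{ on }\mathrm L^2(\Gamma_v),\qquad N(s;U_v)=N(s;\Sigma_v)-\one_{\ell'<0}.
\]
\end{lemma}

\begin{proof}
Consider the single layer operator of $q_s$ on $\Gamma_v$ in the Fourier basis. Since $H_v$ is harmonic in each variable, this operator is the diagonal matrix with entries $\ell'$ for $j=0$ and $1/(2|j|)$ otherwise, plus entries $O(\ell_v(4e^{-\ell_v})^{|j|+|j'|})$ for $(j,j')\ne(0,0)$. It is therefore invertible from $\mathrm W^{-1/2,2}$ to $\mathrm W^{1/2,2}$ and has index $\one_{\ell'<0}$. Its inverse is $\diag(1/\ell',2|j|)+O(e^{-\ell_v/2})$. It follows that the Dirichlet problem on $U_v$ is solvable for all data, so $s\notin\spec U_v$. The inverse is the sum of the Dirichlet-to-Neumann maps of $U_v$ and of the central disc, which gives the formula for $V_v$. Splitting along $\Gamma_v$ as in \eqref{eq:split} gives the count.
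\end{proof}

\begin{lemma}\label{lem:low}
In the units of the parent of $a$, let $0<s\le s_0d_a$. Suppose that $|s-\omega_a|\ge\delta\eps$ if $a$ is regular, and $|s-\omega_k|\ge\eta_k$ if $a=k$ is auxiliary. Then $N(s;U_a)=\one_{\omega_a<s}$ and
\begin{equation}\label{eq:low}
 V_a(s)=-t_a\Pi+O(e^{-\ell_a/2}),\qquad\frac1{t_a}=\frac1{M_a}\Big(\frac1s-\frac1{\omega_a}\Big)+O(1).
\end{equation}
\end{lemma}

\begin{proof}
Work on $\Sigma_a$ in its own units, at frequency $s'=s/d_a\le s_0$. Subtract $-\chi(z)\log|z-z'|$ from the Green's function, where $\chi=1$ on $|z|\le0.4$ and $\chi=0$ on $|z|\ge0.5$. The difference $\psi$ satisfies $q_{s'}(\psi,u)=\int fu$ for all $u$, with $f$ bounded, supported in $|z|\le0.5$, and of integral $1$. Taking $u=1$ shows that the $\mu$-mean of $\psi$ is $-1/(\kappa s')=-1/(sM_a)$.

On functions of mean zero, Lemma \ref{lem:apriori}(a) gives $q_{s'}\ge\CE/2$ and $c_a^2\lesssim\CE$. So the rest of $\psi$ is $O(1)$ in $\mathrm W^{1,2}(|z|<0.4)$, where it is harmonic. Thus $H_a=-1/(sM_a)+O(1)$. The main term of $1/t_a$ has modulus $\gtrsim1/\eps$, so Lemma \ref{lem:neck} applies with $\ell'=-1/t_a$.
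\end{proof}

\subsection{The counting formula}
Let $v$ not be the root. Discard the lowest eigenvalue of $U_v$, and label the others in increasing order as $\lambda^v_\tau$, $\tau\in\CT_v$. For $S\ge s_0$, consider the following property of $y$.

\smallskip\noindent
$\mathrm P(S)$: \emph{for every $v$ other than the root, in the units of $v$,}
\begin{enumerate}
\item[(P1)] \emph{if $\tau\in\CT_v$ and $\min(\tau,\lambda_\tau^v)\le S$, then $|\lambda^v_\tau-\tau|\le3\delta\eps/d_v$;}
\item[(P2)] \emph{if $s_0<s\le S$ and $s\notin\spec U_v$, then, with norms in $\mathrm L^2(\Gamma_v)$,}
\[
 \Big|V_v(s)[f]-\frac{\|\Pi f\|^2}{\ell_v}\Big|\le C_*\Big(1+\frac\eps{\dist(s,\spec U_v)}\Big)\Big(\frac{\|\Pi f\|^2}{\eps\ell_v^2}+e^{-\ell_v/2}\|f\|^2\Big).
\]
\end{enumerate}
Here $C_*$ is an absolute constant, fixed in Section \ref{sec:proof}, and $\eps$ is small in terms of it.

For any vertex $v$ and $\tau\in\CT_v$, define the \emph{predicted eigenvalue} $p_\tau$ to be $\lambda^a_\tau$ if $\tau\in\CT_a$ for a child $a$, and $y_\tau$ otherwise. In the units of $v$, the \emph{special points} are the integers, the $\omega_a$ of regular children, and the $p_\tau$ of regular targets. We call $s\ge s_0$ \emph{good} if it is at least $\delta\eps$ away from all special points and, when $v$ is the root, at least $2\eta_k$ away from each auxiliary $\tau_k$.

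Assume $\mathrm P(S)$. Since $Sd_a\ge4S+4$, the eigenvalues $\lambda^a_\tau\le4S+4$ of all the children lie within $4\delta\eps$ of distinct half-integers. In particular, the special points up to $4S+4$ are $20\delta\eps$ apart.

\begin{prop}\label{prop:count}
Assume $\mathrm P(S)$. Let $v$ be any vertex and, in its units, let $s\le2S+2$ be good. Then $s\notin\spec\Sigma_v$ and
\begin{equation}\label{eq:count}
 N(s;\Sigma_v)=1+\#\{\tau\in\CT_v:p_\tau<s\}.
\end{equation}
If $v$ is not the root, then $|H_v|\le C/\eps$ with $C$ independent of $C_*$.
\end{prop}

The proof treats the children as point scatterers, in the manner of Foldy \cite{Fol}. We use the following standard fact. Let $b$ be a nondegenerate form of finite index, let $l_1,\dots,l_m$ be functionals, and put $K_{ij}=l_i(b^{-1}l_j)$. For a real symmetric matrix $T$,
\begin{equation}\label{eq:inertia}
 \ind\Big(b-\sum T_{ij}l_il_j\Big)-\ind b=\ind\left(-\begin{pmatrix}K&\Id\\ \Id&T\end{pmatrix}\right)-m .
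\end{equation}
To see this, eliminate either $u$ or $(p,r)$ from $b(u)+2p\cdot(l(u)-r)-r\cdot Tr$. The right side is constant along any path of pairs $(K,T)$ on which $\Id-TK$ is invertible.

\begin{proof}[Proof of Proposition \ref{prop:count}]
Let $n_0$ be an integer nearest to $s$, put $x=(s-n_0)/\eps$, and let $f_0,f_1$ belong to the cell $n_0$. By Lemma \ref{lem:low} and the definition of $\lambda_\tau^a$,
\[
 N(s;U_a)=\one_{\omega_a<s}+\#\{\tau\in\CT_a:p_\tau<s\}.
\]
Each cell has six zeros and four poles, and the number of zeros of $f_c$ below $x$ exceeds the number of its poles there by $\one_{f_c(x)>0}$. By \eqref{eq:split}, the formula \eqref{eq:count} is thus equivalent to
\begin{equation}\label{eq:index}
 \ind b_s=2n_0-1+\#\{c:f_c(x)>0\},
\end{equation}
where the right side is read as $1$ if $n_0=0$.

\emph{Step 1: the scatterers.} Write $V_a=-t_a\Pi+E_a$. If $s\le s_0d_a$ we use \eqref{eq:low}. Otherwise put $\Delta_a=\dist(s,\spec U_a)\ge\delta\eps$ and $t_a=-V_a[1]$, and use (P2). Since $d_a\lesssim\ell_a^2$, in both cases $\|E_a\|\lesssim e^{-\ell_a/5}$. In the second case
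\[
 |t_a|\lesssim1/\ell_a+C_*\omega_a^2M_a/\Delta_a .
\]
For auxiliary children these bounds give $\|V_k\|\le\eps^22^{-k}$ at all good $s$, provided $M_k$ is small. For regular children they give
\begin{equation}\label{eq:t}
 |t_a|\lesssim\frac{\eps^2s}{n(|n-s|+\eps)}\quad(n\ge s/2),\qquad|t_a|\lesssim\frac{\eps^2}n+\frac{C_*\eps^2}{\Delta_a}\one_{s>s_0d_a}\quad(n<s/2).
\end{equation}
Let $\CA$ be the set of regular children with $n\le2s$, and $T=\diag(t_a)_{a\in\CA}$. The children's eigenvalues near $s$ lie near distinct half-integers, so $\sum\Delta_a^{-2}\lesssim\eps^{-2}$ over the regular children with $s>s_0d_a$. Hence
\begin{equation}\label{eq:l2}
 \sum_{a\in\CA}t_a^2\lesssim(1+C_*)^2\eps^2 .
\end{equation}
Define $\alpha_a=\pi\eps^2g_a/(\omega_a-s)$ if $|n-s|\le s/25$, and $\alpha_a=0$ otherwise. We claim that
\begin{equation}\label{eq:l1}
 \sum_{a\in\CA}\Big||z_a|^{2s}t_a-\frac{\alpha_a}{2\pi}\Big|\lesssim\eps^2 .
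\end{equation}
Indeed, $|z_a|^{2s}=(g_a/2)^{s/n}$. By \eqref{eq:low}, each term with $n\ge s/2$ is $O(\eps^2/s+t_a^2)$, and these sum to $O(\eps^2)$. For $n<s/2$ use \eqref{eq:t} and $|z_a|^{2s}\le e^{-s/(2n)}$, noting that $s/n\gtrsim n/\eps^2$ when $s>s_0d_a$.

\emph{Step 2: waves along the circle.} On $\mathbb R/2\pi\Z$ consider
\[
 L=-\partial_\theta^2-s^2-2s\sum_a\alpha_a\delta_{\theta_a}.
\]
We show that $L$ is invertible, that the kernel of $4\pi sL^{-1}$ is $O(1/\eps)$, and that $\ind L$ is the right side of \eqref{eq:index}. The sum $\sum|\alpha_a|$ grows like $\eps^2\log s$, so cancellation is needed. It comes from \eqref{eq:balance}.

For a real solution of $Lu=0$ write $u-iu'/s=Ze^{is\theta}$. Then $Z$ is constant between the points $\theta_a$, and jumps at $\theta_a$ by $i\alpha_a(Z+\overline Ze^{-2is\theta_a})$. The arcs $I_n$ with $|n-s|\le s/25$ are disjoint, so we may cross them one at a time. For $n\ne n_0$,
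\[
 \alpha_a=\frac{\pi\eps^2g_a}{n-s}+O\Big(\frac{\eps^3}{(n-s)^2}\Big),\qquad e^{-2is(\theta_a-\theta_n)}=(-1)^j+O\Big(\frac{|n-s|}n\Big).
\]
Since $\sum g_j=4$ and $\sum(-1)^jg_j=0$, crossing $I_n$ rotates $Z$ by the angle $4\pi\eps^2/(n-s)$, up to an error of norm $O(\eps^2/s+\eps^3(n-s)^{-2})$. These errors sum to $O(\eps^2)$. So do the angles, because the range of $n$ is symmetric about $s$. All partial transfer matrices are therefore bounded. Taking $\theta_{n_0}$ as the origin, the monodromy is
\[
 Z\mapsto e^{2\pi is}\big(Z+2iA_0\operatorname{Re}Z-2A_1\operatorname{Im}Z\big)+O(\eps^2|Z|).
\]
Here $A_c=\pi\eps(f_c(x)-x)$, or $A_c=0$ if the cell $n_0$ does not occur in $L$.

If $|x|\ge20$, then $|e^{2\pi is}-1|\ge80\eps$ and $2|A_c|\le\eps$. If $|x|<20$, the monodromy minus the identity is
\[
 2\pi\eps\begin{pmatrix}0&-f_1(x)\\ f_0(x)&0\end{pmatrix}+O(\eps^2),
\]
and $|f_c(x)|\ge\delta$ because $s$ is good. In both cases this difference has an inverse of norm $O(1/\eps)$, which gives the bound on the kernel.

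These estimates persist while the $\alpha_a$ with $n\ne n_0$ are scaled down to zero, so that deformation preserves $\ind L$. If $|x|\ge20$ we can remove the cell $n_0$ as well. The index is then $\#\{j\in\Z:|j|<s\}$, as required. If $|x|<20$, note that the kernel of $4\pi s(-\partial_\theta^2-s^2)^{-1}$ is, for $|\theta|\le2\pi$,
\[
 \gamma_s(\theta)=\sum_{j\in\Z}\frac{2se^{ij\theta}}{j^2-s^2}=-\frac{2\pi\cos s(|\theta|-\pi)}{\sin\pi s}=-\frac{2\cos n_0\theta}{\eps x}+O(1).
\]
In \eqref{eq:inertia} for the four remaining points, the $O(1)$ term changes $TK$ by $O(\eps)$ and can be removed. What is left describes the passage from $-\frac\eps2x(X^2+Y^2)$ to $-\frac\eps2(f_0(x)X^2+f_1(x)Y^2)$ on $\mathbb R^2$. The index changes by $\#\{c:f_c(x)>0\}-2\cdot\one_{x>0}$, again as required.

\emph{Step 3: the near field.} Write $|z|=e^{-h}$ and $|z'|=e^{-h'}$, let $\theta\in[-\pi,\pi]$ be the angle between $z$ and $z'$, and put $\xi=s(h+h')$. The Green's function of $b_s^0$ is
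\[
 \log\Big|\frac{1-z\overline{z'}}{z-z'}\Big|+\sum_{j\in\Z}\frac{|zz'|^{|j|}e^{ij\theta}}{|j|-s}=W(z,z')+R(z,z'),\qquad W=|zz'|^s\gamma_s(\theta).
\]
Here $R$ is the sum of the logarithm and of
\[
 R_1=\frac1s\sum_{j\in\Z}r(|j|/s)e^{ij\theta},\qquad r(t)=\frac{e^{-\xi t}-e^{-\xi}}{t-1}+\frac{e^{-\xi}}{t+1}.
\]
For $\xi\le1$ we have $|r(t)|\lesssim e^{-\xi t}(1+t)^{-1}+(1+t)^{-2}$. For $\xi\gtrsim1$ and $m=0,1,2$ we have $|r^{(m)}(t)|\lesssim\xi^me^{-\xi t}+e^{-\xi/4}(1+t)^{-2}$. Summing directly, or twice by parts, gives
\begin{equation}\label{eq:R1}
 |R_1|\lesssim\log(2+1/\xi),\qquad\text{and}\qquad|R_1|\lesssim\min\Big(\frac1s+\frac1\xi,\ \frac\xi{s^2\theta^2}\Big)\ \text{ if }\xi\gtrsim1 .
\end{equation}
Every $a\in\CA$ has $h_a\gtrsim1/s$. Thus, for $z\notin B_a$ and $\hat h=\min(1,\max(h,1/s))$,
\begin{equation}\label{eq:R}
 |R(z,z_a)|\lesssim\frac{\hat hh_a}{(\hat h+h_a)^2+\theta^2}.
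\end{equation}
Let $K$ be the matrix in \eqref{eq:inertia} for $b_s^0$ and the means over the $\Gamma_a$, $a\in\CA$. By the mean value property $K=W+R$, where the kernels are evaluated at the points $z_a$, except that $R_{aa}$ is an averaged value of size $O(1)$.

Each arc of length $1/m$ contains $O(1)$ angles $\theta_a$ with $m\le n<2m$. Summing \eqref{eq:R} first over these and then over dyadic $m$, we get
\[
 \sum_{a'}|R_{aa'}|\sqrt{h_{a'}}\lesssim\sum_m\frac{h_am^{-1/2}}{h_a+1/m}\lesssim\sqrt{h_a},\qquad\sum_a|R(z,z_a)|^2\lesssim\sum_m\frac{\hat h^2/m}{(\hat h+1/m)^3}\lesssim1 .
\]
By Schur's test, the matrix $(|R_{aa'}|)$ is bounded on $\ell^2$. Put
\[
 T'=T(\Id-RT)^{-1}=T+TR(\Id-TR)^{-1}T,\qquad\Theta=\diag(|z_a|^s).
\]
By \eqref{eq:l2} and \eqref{eq:l1},
\[
 \Theta T'\Theta=\diag(\alpha_a/2\pi)+Q,\qquad\sum_{a,a'}|Q_{aa'}|\lesssim(1+C_*)^2\eps^2 .
\]
The kernel in Step 2 is $O(1/\eps)$, so the Neumann series in $Q$ converges for small $\eps$. Hence $\Id-T'W$ is invertible, and the kernel
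\[
 W'(z,z')=W(z,z')+W(z,\cdot)(\Id-T'W)^{-1}T'W(\cdot,z')
\]
is $O(1/\eps)$. Consequently $\Id-TK=(\Id-TR)(\Id-T'W)$ is invertible. It remains so while we scale first $R$ and then $Q$ to zero. Since $\ind b_s^0=\ind(-\partial_\theta^2-s^2)$, \eqref{eq:inertia} shows that
\[
 b_s^1(u)=b_s^0(u)-\sum_{a\in\CA}t_a\big(\Pi(u|_{\Gamma_a})\big)^2
\]
is nondegenerate and has index $\ind L$. For $z,z'$ outside the discs $B_a$, the resolvent identity expresses its Green's function as
\[
 G^1(z,z')=R(z,z')+R(z,\cdot)T'R(\cdot,z')+\iint W'\de\nu_z\de\nu_{z'},
\]
where $\nu_z=\delta_z+\sum_a(T'R(\cdot,z))_a\delta_{z_a}$. By Cauchy--Schwarz and \eqref{eq:l2}, $\nu_z$ has total variation at most $2$ for small $\eps$. Therefore $G^1=R+O(1/\eps)$.

\emph{Step 4: the remaining terms.} The form $b_s-b_s^1$ is given by the operators $\tilde V_a=E_a$ for $a\in\CA$, and $\tilde V_a=V_a$ otherwise. Put $m_a=\log(2+n/s)$ for regular children and $m_k=k$ for auxiliary ones. By \eqref{eq:R1}, the norm of $G^1$ in $\mathrm L^2(\Gamma_a\times\Gamma_{a'})$ is $O(m_am_{a'}/\eps)$. By Step 1,
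\[
 \sum_a\|\tilde V_a\|m_a^2\lesssim\eps^2+\sum_{n>2s}\frac{\eps^2s}{n^2}\log^2(2+n/s)\lesssim\eps^2 .
\]
So $|\tilde V|^{1/2}G^1|\tilde V|^{1/2}$ has norm $O(\eps)$ on $\bigoplus\mathrm L^2(\Gamma_a)$. Switching on this compact perturbation preserves nondegeneracy and the index, which proves \eqref{eq:index}. If $v$ is not the root, it changes the Green's function on $|z|,|z'|\le1/4$ by $O(1)$. Thus $H_v=O(1/\eps)$. The constant $C_*$ has affected only how small $\eps$ must be.
\end{proof}

\section{Proof of Theorem \ref{thm:weighted}}\label{sec:proof}

An eigenvalue created deep in the tree can pass many other targets as $y$ varies. We therefore correct it one generation at a time, each time on the scale of that generation.

\subsection{The fixed point}
The regular targets are $20\delta\eps$ apart. The intervals $[\tau_k-2\eta_k,\tau_k+2\eta_k]$ around the auxiliary targets are disjoint and have total length at most $\delta\eps/25$. For each regular $\tau$ fix an interval $J_\tau\ni\tau$ whose endpoints avoid them and lie at distance between $4\delta\eps$ and $5\delta\eps$ from $\tau$.

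Let $v_0,\dots,v_m$ be the path from the owner of $\tau$ to the root. In the units of the root, put
\[
 \lambda_{-1}=y_\tau,\qquad\lambda_i=\lambda_\tau^{v_i}\quad(0\le i<m),\qquad\lambda_m=\tau+\sum_{\tau_k\in J_\tau}\big(\sigma_k(U,\mu)-\tau_k\big).
\]
With the truncation $[t]_r=\max(-r,\min(t,r))$, define
\[
 \Phi_\tau(y)=\tau-\sum_{i=0}^m[\lambda_i-\lambda_{i-1}]_{2\delta\eps D_{v_i}}
\]
for regular $\tau$, and
\[
 \Phi_{\tau_k}(y)=\tau_k-[\sigma_k(U,\mu)-y_{\tau_k}]_{\eta_k}
\]
for auxiliary $\tau_k$. Since $D_{v_{i+1}}\le\eps^2D_{v_i}$, the map $\Phi$ preserves \eqref{eq:box}. It is continuous by Lemma \ref{lem:apriori}(b). By the Schauder--Tychonoff theorem it has a fixed point $y$, which we now fix.

Call a truncation \emph{inactive} if it does not change its argument. If those numbered $0,\dots,i$ are inactive for $\tau$, the sum telescopes and gives
\begin{equation}\label{eq:tele}
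 |\lambda_i-\tau|\le\sum_{j>i}2\delta\eps D_{v_j}.
\end{equation}
The right side is at most $3\delta\eps D_{v_{i+1}}$ for $i<m$, and is zero for $i=m$.

\subsection{Induction on the frequency}
We prove $\mathrm P(S)$ for $S=s_0,2s_0,4s_0,\dots$, with (P1) in the stronger form that the truncations for $\tau$ up to and including the vertex $v$ are inactive. This implies (P1) by \eqref{eq:tele}.

For $S=s_0$ there is nothing to check. Indeed, in the units of $v$, all targets in $\CT_v$ exceed $1/2$, and $\lambda_\tau^v\ge\sigma_1(\Sigma_v,\mu)\ge2s_0$.

Assume the statement for $S$, and work in the units of a vertex $v$ other than the root. At good $s\le2S+2$, Proposition \ref{prop:count} and Lemma \ref{lem:neck} give $\ell'=\ell_v+O(1/\eps)>0$ and
\begin{equation}\label{eq:countU}
 N(s;U_v)=1+\#\{\tau\in\CT_v:p_\tau<s\}.
\end{equation}
In this range $|p_\tau-\tau|\le3\delta\eps$, so the $p_\tau$ are ordered like the $\tau$. If $\tau\le2S+1$, we apply \eqref{eq:countU} at $p_\tau\pm\delta\eps$ and find $|\lambda_\tau^v-p_\tau|\le\delta\eps$. The truncation at $v$ is then inactive, and the earlier ones are inactive by hypothesis. If $\tau>2S+1$, then \eqref{eq:countU} at a good point of $(2S,2S+1/2)$ gives $\lambda^v_\tau>2S$. This proves the stronger form of (P1) for $2S$.

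For (P2), fix $f$ and put
\[
 F(s)=V_v(s)[f]-\frac{\|\Pi f\|^2}{\ell_v},\qquad B=\frac{\|\Pi f\|^2}{\eps\ell_v^2}+e^{-\ell_v/2}\|f\|^2 .
\]
By Lemma \ref{lem:neck}, $|F|\lesssim B$ at good points. For $s_0<s\le2S$, the interval $[s,s+4\delta\eps]$ contains a good interval of length $\delta\eps$. Since $F'(s)=-\|u_s\|^2$, the mean value theorem provides a point $s_*$ in it with $\|u_{s_*}\|^2\lesssim B/\eps$.

Let $\Lambda$ be the Steklov operator of $U_v$. On the boundary, $u_s=u_{s_*}+(s-s_*)(\Lambda-s)^{-1}u_{s_*}$. Green's formula gives $F(s)-F(s_*)=-(s-s_*)\langle u_s,u_{s_*}\rangle$. Hence
\[
 |F(s)|\lesssim B\Big(1+\frac\eps{\dist(s,\spec U_v)}\Big).
\]
The implied constant does not depend on $C_*$, and we take it as $C_*$. This closes the induction.

\subsection{The root}
We now know that \eqref{eq:count} holds for $U$ at every good $s$. For each regular $\tau$, all truncations but the last are inactive, so $|p_\tau-\tau|\le2\delta\eps$. The endpoints of $J_\tau$ are therefore good, and at each of them
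\begin{equation}\label{eq:ends}
 N(s;U)=\#\{k\ge0:\tau_k<s\}.
\end{equation}
For each auxiliary $\tau_k$, Lemma \ref{lem:aux} provides an eigenvalue $e_k$ with $|e_k-y_{\tau_k}|\le\eta_k$. Thus $|e_k-\tau_k|\le2\eta_k$, and the $e_k$ are positive and distinct. By \eqref{eq:ends}, they exhaust the positive eigenvalues outside the intervals $J_\tau$, so there $e_k=\sigma_k(U,\mu)$.

Each $J_\tau$ contains exactly one further eigenvalue $e$, counting multiplicity. There are good points on both sides of $p_\tau$ at distance between $\delta\eps$ and $1.1\delta\eps$, and \eqref{eq:count} at these points gives $|e-p_\tau|\le1.1\delta\eps$. Moreover,
\[
 |\lambda_m-e|=\Big|\sum(e_k-\tau_k)\Big|\le\sum2\eta_k\le\frac{\min(\delta\eps,g)}{50},
\]
where the sums run over the auxiliary targets in $J_\tau$, and $g$ is the least gap between targets in $J_\tau$ (infinite if there is only one). Hence $|\lambda_m-p_\tau|<2\delta\eps$. The last truncation is inactive, and \eqref{eq:tele} gives $\lambda_m=\tau$.

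It follows that $e$ and the $e_k$ in $J_\tau$ lie within $g/50$ of their targets, and so appear in the same order. Thus $e_k=\sigma_k(U,\mu)$ for every auxiliary $\tau_k$. The truncation in $\Phi_{\tau_k}$ is then inactive, and the fixed point equation reads $\sigma_k(U,\mu)=\tau_k$. Finally, $\lambda_m=\tau$ gives the same equality for the one regular target in each $J_\tau$. This proves Theorem \ref{thm:weighted}, and with it Theorem \ref{thm:main}. \qed

\section{Further remarks and open questions}\label{sec:remarks}

\subsection{Multiplicities}
The proof of (ii)$\Rightarrow$(i) does not use simplicity, but the construction does. Already for smooth planar domains, nodal arguments bound the multiplicity of each eigenvalue \cite{Jam,KKP}. A version of Theorem \ref{thm:main} with repeated values should therefore involve further conditions, and we do not determine them.

\subsection{Jordan domains}
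Our resonators are holes, so a boundary wave of much higher frequency does not reach them. A resonator attached along the boundary would eventually be resolved by such waves, and Proposition \ref{prop:count} does not cover that regime. We do not know whether $\Omega$ in Theorem \ref{thm:main} can always be taken simply connected. Nor do we know which unbounded gaps become possible when the boundary contains no smooth arc.

\end{document}
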